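\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\title[Mass conservation without weak solutions]{Non-existence of global weak and renormalised solutions for reaction-diffusion systems with mass conservation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\begin{abstract}
Preservation of positivity and conservation of mass are shown to be insufficient for the global existence of weak solutions to reaction-diffusion systems. On every smooth bounded domain, in every dimension, we construct an autonomous system with these two properties, homogeneous Neumann conditions and smooth nonlinearities of polynomial growth which, for some smooth positive data, has neither a global weak nor a global renormalised solution. A fixed amount of mass passes back and forth between two species infinitely often in finite time. After that time, the solutions of a sequence of truncated systems have no almost everywhere convergent subsequence. The proof shows that three species with different diffusion coefficients can sustain arbitrarily high concentrations on a rapidly oscillating surface while reacting on that surface only.
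\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}
Throughout, $\Omega\subset\R^n$, $n\ge1$, is a smooth bounded domain with outer normal $\nu$. This paper is concerned with the system
\begin{equation}\label{sys}
\begin{cases}
\pa_tu_i-d_i\Delta u_i=f_i(u), &x\in\Omega,\ t>0,\\
\nabla u_i\cdot\nu=0, &x\in\pa\Omega,\ t>0,\\
u_i(x,0)=u_{i0}(x), &x\in\Omega,
\end{cases}\qquad i=1,\dots,m,
\end{equation}
where $d_i>0$ and $0\le u_{i0}\in L^\infty(\Omega)$. We write $|u|=\sum_i|u_i|$ and impose the following conditions on the nonlinearities.
\begin{enumerate}[label=(A\arabic*),ref=A\arabic*]
\item\label{A1} (Smoothness and Quasi-Positivity) $f\in C^\infty(\R^m;\R^m)$, and $f_i(u)\ge0$ whenever $u\in\R^m_+$ and $u_i=0$.
\item\label{A2} (Mass Conservation) $\sum_{i=1}^mf_i(u)=0$ for all $u$.
\item\label{A3} (Polynomial Growth) $|f(u)|\le C_f(1+|u|^N)$ for all $u$ and some constants $C_f,N$.
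\end{enumerate}

Under these conditions \eqref{sys} has a unique nonnegative classical solution on a maximal interval $(0,T_{\max})$, see \cite{Ama85}. Adding the equations gives the conservation law
\begin{equation}\label{law}
\pa_t\sum_iu_i=\Delta\sum_id_iu_i .
\end{equation}
If all $d_i$ coincide, the maximum principle applies to \eqref{law} and the solution is global and bounded. In general, \eqref{law} yields a bound in $L^\infty(0,T;L^1(\Omega))$ and, by duality, a bound in $L^2(\Omega\times(0,T))$. How much global solvability follows from this structure is the guiding question of the theory of systems with control of mass.

\medskip
We recall the main known answers and refer to the survey \cite{Pie10} for the history. For quadratic or slightly super-quadratic nonlinearities, classical solutions are global in all dimensions. Following \cite{Kan90,CGV19,Sou18}, this was proved under mass control alone by Fellner, Morgan and Tang \cite{FMT20}. The same authors showed in \cite{FMT19} that the solutions are bounded uniformly in time if mass is dissipated. Any given polynomial growth is admissible if the $d_i$ are close enough to each other \cite{CDF14}. On the other hand, Pierre and Schmitt \cite{PS97,PS23} constructed mass dissipating systems whose solutions blow up in $L^\infty$ in finite time. Their solutions can be continued as global weak solutions.

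These examples moved the general question to the level of weak solutions. Pierre \cite{Pie03} proved that a global weak solution exists whenever the nonlinearities are a priori bounded in $L^1$; see \cite{DFPV07} for the application to quadratic systems. Fischer \cite{Fis15} obtained global renormalised solutions, without any growth restriction, under the entropy inequality
\begin{equation}\label{entropy}
\sum_if_i(u)(\log u_i+\mu_i)\le0\qquad\text{on }(0,\infty)^m,\quad\text{for some }\mu\in\R^m,
\end{equation}
see also \cite{Fis17,HT26}. Lankeit and Winkler \cite{LW22} constructed generalised solutions under a restriction on the cross-absorption terms. Each of these theorems needs a hypothesis beyond \eqref{A1}--\eqref{A3}. Whether positivity and control of mass are by themselves enough for a global solution in some weak sense has, to our knowledge, remained open; see the open problems at the end of \cite{Pie10}. We show that they are not.

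\medskip
Let $0<T'<\infty$. A nonnegative function $u$ is a \emph{weak solution} on $(0,T')$ if $f(u)\in L^1(\Omega\times(0,T'))^m$ and each $u_i$ is given by Duhamel's formula for the Neumann heat semigroup. A nonnegative $u\in L^\infty(0,T';L^1(\Omega))^m$ is a \emph{renormalised solution} on $(0,T')$ if the following two conditions hold. First, for all $\xi\in C_c^\infty(\R^m)$ we have $\xi(u)\in L^2(0,T';H^1(\Omega))$, which defines $\nabla u$ almost everywhere, and
\begin{multline}\label{ren}
-\int_\Omega\xi(u_0)\psi(\cdot,0)-\iint\xi(u)\pa_t\psi
=-\sum_{i,j}\iint d_i\psi\,\pa_i\pa_j\xi(u)\nabla u_i\cdot\nabla u_j\\
-\sum_i\iint d_i\pa_i\xi(u)\nabla u_i\cdot\nabla\psi+\sum_i\iint\pa_i\xi(u)f_i(u)\psi
\end{multline}
for all $\psi\in C_c^\infty(\overline\Omega\times[0,T'))$. Second,
\begin{equation}\label{infty}
\lim_{k\to\infty}\frac1k\iint_{\{|u|\le k\}}|\nabla u|^2=0 .
\end{equation}
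This class contains the solutions of \cite{Fis15}, for which $\nabla\sqrt{u_i}\in L^2$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$, $n\ge1$, be a smooth bounded domain, let $m\ge n+4$, and let $d_1,\dots,d_m>0$ with $d_1,d_2,d_3$ pairwise different. Then there are a nonlinearity $f$ satisfying \eqref{A1}--\eqref{A3}, strictly positive data $u_0\in C^\infty(\overline\Omega)^m$ and a time $T\in(0,\infty)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The classical solution of \eqref{sys} has $T_{\max}=T$. The mass $\int_\Omega u_1(t)$ has no limit as $t\uparrow T$, and neither has $\int_\Omega\xi(u(t))$ for a suitable $\xi\in C_c^\infty(\R^m)$.
\item For $T'\ge T$, system \eqref{sys} has no weak solution and no renormalised solution on $(0,T')$.
\item There are bounded, globally Lipschitz nonlinearities $f^l$, $l\ge1$, which satisfy \eqref{A1}--\eqref{A3} uniformly in $l$ and equal $f$ on $\{|u|\le l\}$, such that the corresponding global classical solutions with data $u_0$ have no subsequence converging almost everywhere in $\Omega\times I$, for any open interval $\emptyset\ne I\subset(T,2T)$.
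\end{enumerate}
The exponent $N$ in \eqref{A3} depends only on $n,d_1,d_2,d_3$.
\end{theorem}

\begin{remark}
Thus the $L^1$ bound in \cite{Pie03} cannot be dropped, and the entropy inequality in \cite{Fis15} cannot be replaced by mass conservation. The obstruction does not depend on the details of the definitions. By (i), $u(t)$ converges neither in distributions nor in measure as $t\uparrow T$. In particular, the classical solution has no continuation satisfying \eqref{ren}, even if \eqref{infty} is abandoned.
\end{remark}

\begin{remark}
Our exponent $N$ is large and not explicit. By \cite{FMT20} it must exceed $2$, and by \cite{CDF14} it must tend to infinity when the diffusion coefficients approach each other. Our $f$ is not a polynomial, so autonomous mass action kinetics are not covered. We also leave open the case in which the $d_i$ take exactly two values.
\end{remark}

Only three species react in Theorem \ref{thm:main}. The others solve the heat equation and serve to remove a smooth dependence of $f$ on $(x,t)$. For the three reacting species we prove a more general statement: as $t\uparrow T$, their behaviour is essentially unrestricted apart from \eqref{law}. After a translation and a parabolic rescaling we may assume that $\overline B_6\subset\Omega$, where $B_R=\{x\in\R^n:|x|<R\}$ is the Euclidean ball. We put $\cS=B_3\setminus\overline B_2$ and $\one=(1,1,1)$.

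\begin{theorem}\label{thm:flex}
Let $d_1,d_2,d_3>0$ be pairwise different. There is $N=N(n,d_1,d_2,d_3)$ such that the following holds. Let $\overline B_6\subset\Omega$, let $0<\tau_1<\tau_2<\cdots$ converge to $T<\infty$, and let $c_0,\varepsilon>0$. Let $\bar u^l\in C^\infty(\overline\Omega\times[0,2T])^3$, $l\ge0$, be any functions which satisfy \eqref{law} and
\[
\bar u^0\equiv\one,\qquad \bar u_i^l\ge c_0,\qquad
\operatorname{supp}(\bar u^l-\bar u^{l-1})\subset\cS\times[\tau_l,2T]\quad(l\ge1).
\]
Then there are $\R^3$-valued functions $f(x,t,v)$ and $f^l(x,t,v)$, $l\ge1$, smooth on $\R^n\times\R\times\R^3$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item they satisfy \eqref{A1}--\eqref{A3} with exponent $N$, uniformly in $x,t,l$, and they vanish for $(x,t)$ outside a fixed compact subset of $\overline B_4\times(0,3T)$;
\item each $f^l$ is bounded with bounded derivatives, and $f^l=f$ if $|v|\le l$ or $t\le\tau_l$;
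\item the classical solution $u^l$ of \eqref{sys} with $m=3$, nonlinearity $f^l(x,t,\cdot)$ and data $\one$ satisfies
\[
u_i^l\ge\frac{c_0}2,\qquad \|u^l(t)-\bar u^l(t)\|_{1,\Omega}\le\varepsilon\qquad\text{for }0\le t\le2T .
\]
\end{enumerate}
\end{theorem}

We now outline the proof. The functions $\bar u^l$ may require arbitrarily fast reactions at concentrations of order one, while a fixed smooth $f$ is fast only where $|u|$ is large. We therefore let the reactions take place on a moving sphere $\{|x|=\gamma(t)\}$ on which $|u|$ is huge, and let this sphere sweep $\cS$ many times. The difficulty is to keep $|u|$ huge at \emph{every} moment, with little mass, by reactions confined to the sphere itself.

Suppose that the sphere crosses a region very quickly while exchanging mass between the species. The immediate change of each concentration is then independent of its diffusion coefficient. With three species there is always a direction of exchange which preserves the sum $u_1+u_2+u_3$ and, to first order, the product $u_1u_2u_3$. The delayed effect of earlier crossings does depend on the diffusion coefficients, and it can be shaped so as to increase the product along the whole path. In this way, one small periodic oscillation of $\gamma$ multiplies the product by a fixed factor larger than one. Repeating the step on a geometric sequence of scales raises the concentration to any level at polynomial cost. Finally, each such sphere is created inside the region where the previous one has already made $|u|$ large.

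As in \cite{PS97}, the solution is built first and the nonlinearity is read off from it. The inductive addition of faster and faster oscillations is borrowed from convex integration \cite{Nas54,DS09}. Curves oscillating on all parabolic scales were used by Kaufman and Wu \cite{KW80} to produce singular caloric measures. Lemma \ref{lem:runge} is a statement of Runge type, proved by the customary duality argument; compare \cite{Jon75}.

\medskip
\textbf{Organisation of the paper.} Section \ref{sec:prelim} collects estimates for heat potentials of moving spheres. Section \ref{sec:flex} contains the construction and proves Theorem \ref{thm:flex}. In Section \ref{sec:appl} we apply it to prove Theorem \ref{thm:main}.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $\|\cdot\|_{p,E}$ is the norm of $L^p(E)$. For an interval $I$,
\[
[v]_I=\sup_{x,x'\in\R^n,\ t,t'\in I}\frac{|v(x,t)-v(x',t')|}{|x-x'|^{1/2}+|t-t'|^{1/4}} .
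\]
\item $\Phi_i(x,t)$ and $g_i(x,t)$ are the heat kernels with diffusion coefficient $d_i$ on $\R^n$ and on $\R$, respectively. Both vanish for $t\le0$. Convolutions are in space and time.
\item $\sigma$ is the uniform probability measure on the unit sphere, $e$ is a unit vector, and $a(y)$ is the area of the sphere of radius $y$, with $a(y)=2$ if $n=1$.
\item The constant $C$ may change from line to line. It depends only on $n,d_1,d_2,d_3$, except in Lemma \ref{lem:neumann}, Section \ref{sec:assembly} and Section \ref{sec:appl}, where it may also depend on $\Omega$ and $T$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
Let $\gamma$ be a continuous curve with values in $[1,4]$ and let $q(s,\theta)$ be bounded. We write $\mu[\gamma,q]$ for the measure on $\R^n\times\R$ given by
\[
\int\psi\,d\mu[\gamma,q]=\iint\psi(\gamma(s)\theta,s)\,q(s,\theta)\,d\sigma(\theta)\,ds,
\]
and $P_i[\gamma,q]=\Phi_i*\mu[\gamma,q]$ for its heat potential. If $q$ depends on time only, the potential is radial and
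\[
P_i[\gamma,q](x,t)=\int_{-\infty}^tG_i(x,\gamma(s),t-s)q(s)\,ds,\qquad
G_i(x,y,t)=\int\Phi_i(x-y\theta,t)\,d\sigma(\theta).
\]
A ball of radius $R$ has $\sigma$-measure at most $CR^{n-1}$. Hence the Gaussian bounds for $\Phi_i$ give
\begin{equation}\label{kernel}
\int|\pa_x^\alpha\pa_t^b\Phi_i(x-y\theta,t)|\,d\sigma(\theta)\le C_{\alpha,b}\,t^{-(1+|\alpha|+2b)/2}
\qquad(x\in\R^n,\ 1\le y\le4,\ t>0).
\end{equation}
Moreover, the identity $|Re-R'\theta|^2=(R-R')^2+RR'|e-\theta|^2$ shows that
\begin{equation}\label{flat}
\rho\,a(y)\,G_i\big((y+\rho z)e,\ y+\rho z',\ \rho^2t\big)\longrightarrow g_i(z-z',t)\qquad\text{as }\rho\to0,
\end{equation}
uniformly for $y\in[1,4]$ and for $(z,z',t)$ in compact subsets of $\R^2\times(0,\infty)$.

\begin{lemma}[Potentials of short pieces]\label{lem:block}
Let $q,\tilde q$ vanish for times outside $B=[t_0,t_0+\rho^2)$, and let $|q|,|\tilde q|\le1/\rho$.
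\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\|P_i[\gamma,q]\|_\infty+\rho^{1/2}\big[P_i[\gamma,q]\big]_\R\le C$.
\item Suppose that $q,\tilde q$ depend on time only, that $\gamma$ and $\tilde\gamma$ stay within $2\rho$ of some $y_0\in[1,4]$ during $B$, and that
\[
\int_Bq=\int_B\tilde q,\qquad\int_B\gamma q=\int_B\tilde\gamma\tilde q .
\]
Then $v=P_i[\gamma,q]-P_i[\tilde\gamma,\tilde q]$ satisfies, for all $t$,
\[
\|v(t)\|_{\infty,\R^n}+\rho^{1/2}[v]_{[t-\rho^2,t+\rho^2]}\le C\Big(1+\frac{|t-t_0|}{\rho^2}\Big)^{-3/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The supremum bound follows directly from \eqref{kernel}. Let $t\le t'$ and $h=|x-x'|+(t'-t)^{1/2}$. By \eqref{kernel}, a time $s<t$ contributes at most
\[
C\rho^{-1}\min\{(t-s)^{-1/2},\,h(t-s)^{-1}\}\le C\rho^{-1}h^{1/2}(t-s)^{-3/4}
\]
to the difference of the values at $(x,t)$ and $(x',t')$. The integral of this over $s\in B$ is at most $C(h/\rho)^{1/2}$. The times $s\in(t,t')$ contribute at most $C\rho^{-1}\min\{h,\rho\}$, which obeys the same bound.

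(ii) For $t<t_0-\rho^2$ the left-hand side vanishes, and for $|t-t_0|\le4\rho^2$ we use (i). Let $t>t_0+4\rho^2$ and $|t'-t|\le\rho^2$. For $s\in B$ and $y\in[1,4]$ with $|y-y_0|\le2\rho$, Taylor's formula and \eqref{kernel} give
\[
G_i(x,y,t'-s)=G_i(x,y_0,t'-t_0)+(y-y_0)\,\pa_yG_i(x,y_0,t'-t_0)+O\big(\rho^2(t-t_0)^{-3/2}\big).
\]
The first two terms cancel in $v$. Expanding $\nabla_xG_i$ and $\pa_tG_i$ in the same way, we obtain $|v|+\rho|\nabla v|+\rho^2|\pa_tv|\le C\rho^3(t-t_0)^{-3/2}$ at $(x,t')$. This implies the claim.
\end{proof}

From now on $\overline B_6\subset\Omega$. Let $\cN_iF$ denote the solution of $\pa_tw-d_i\Delta w=F$ in $\Omega$ with zero initial and Neumann data.

\begin{lemma}[Influence of the boundary]\label{lem:neumann}
Let $F_1,F_2,F_3$ be smooth and supported in $\overline B_4\times(0,\infty)$, and let $\Omega'$ be the $1$-neighbourhood of $\Omega$. Then
\begin{equation}\label{corr}
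\|\cN_iF_i-\Phi_i*F_i\|_{\infty,\Omega\times(0,2T)}\le C\sup_{t\le2T}\|(\Phi_i*F_i)(t)\|_{1,\Omega'} .
\end{equation}
If $\sum_iF_i=0$ and $W_i:=1+\Phi_i*F_i\ge0$ for all $i$, then for $0\le t\le2T$
\begin{equation}\label{cheap}
\cN_iF_i\ge W_i-C\quad\text{in }\Omega,\qquad\|(\cN_iF_i)(t)\|_{1,\Omega}\le C .
\end{equation}
The constants do not depend on the $F_i$.
\end{lemma}
\begin{proof}
The function $\Phi_i*F_i$ solves the heat equation near $\pa\Omega$ for all $t\in\R$. By interior estimates, its gradient on $\pa\Omega\times(0,2T)$ is bounded by the right-hand side of \eqref{corr}. The difference in \eqref{corr} solves the heat equation in $\Omega$ with zero initial data. We compare it with multiples of $Ct+\psi(x)$, where $\psi\ge0$ is smooth and $\nabla\psi\cdot\nu\ge1$, and obtain \eqref{corr}.

Now let $W_i\ge0$. The maximum principle in the half-spaces $\{x\cdot\theta>4\}$, $|\theta|=1$, gives $(1-W_i)_+\le\exp(4-|x|+d_it)$. Since $\sum_i\int_{\R^n}(W_i-1)\,dx=0$, it follows that
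\[
\sum_i\|W_i(t)-1\|_{1,\R^n}=2\sum_i\|(1-W_i(t))_+\|_{1,\R^n}\le C .
\]
Together with \eqref{corr} this proves \eqref{cheap}.
\end{proof}

A \emph{zigzag of speed $c$} is a curve which starts in $[\frac32,\frac72]$ and moves with constant speed $c$, first to the interval $[2,3]$ and then back and forth between its endpoints. Let $\chi_\eta\ge0$ be a standard mollifier on $\R^{n+1}$, supported in the ball of radius $\eta$. For $F\in C_c^\infty(\cS\times(0,\infty))$ and a curve $\gamma$ defined at all times at which $F\ne0$, we set
\[
F_{\gamma,\eta}=\chi_\eta*\mu[\gamma,q],\qquad q(s,\theta)=a(\gamma(s))\,F(\gamma(s)\theta,s).
\]
This moves the source $F$ into a thin neighbourhood of the moving sphere.

\begin{lemma}[Sweeping]\label{lem:sweep}
For $F\in C_c^\infty(\cS\times(0,\infty))$ and $\varepsilon'>0$ there is $r(F,\varepsilon')>0$ with the following property. If $\eta\le r\le r(F,\varepsilon')$ and $\gamma$ is within $2r$ of a zigzag of speed $r^{-1/2}$, then
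\[
\|\cN_iF_{\gamma,\eta}-\cN_iF\|_{\infty,\Omega\times(0,2T)}\le\varepsilon' .
\]
\end{lemma}
\begin{proof}
Take any sequence of such triples $(r,\eta,\gamma)$ with $r\to0$. During each crossing, which lasts $r^{1/2}$, the zigzag is uniformly distributed on $[2,3]$. Integration in polar coordinates therefore shows that $F_{\gamma,\eta}\to F$ weakly as measures, with supports in a fixed compact set. Hence $\Phi_i*F_{\gamma,\eta}\to\Phi_i*F$ in distributions. By Lemma \ref{lem:block}(i), with $\rho$ fixed, these potentials are uniformly bounded and equicontinuous. So they converge locally uniformly, and \eqref{corr} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:flex}}\label{sec:flex}

\subsection{A periodic problem on the line}
Fix an irrational number $\lambda\in(0,1/7)$. Put $s_b=b\lambda$ for $b=1,\dots,6$, and $s_{b+6}=s_b+1$ for $b\in\Z$. Let $\Gamma_\infty$ be the $1$-periodic square wave which equals $1$ on $(s_b,s_{b+1})$ for odd $b$ and $-1$ for even $b$. Let $K$ be the compact subset of the cylinder $\R\times(\R/\Z)$ formed by the graph $\{x=\Gamma_\infty(t)\}$ and the six segments $[-1,1]\times\{s_b\}$.

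Given real functions $\varphi_1,\dots,\varphi_6\in C_c^\infty(-1,1)$, we put $\varphi_{b+6}=\varphi_b$ and release the source $\varphi_b''$ at time $s_b$. This produces the fields
\begin{equation}\label{hi}
h_i(x,t)=\sum_{b:\,s_b<t}\int g_i(x-y,t-s_b)\,\varphi_b''(y)\,dy .
\end{equation}
The terms are $O((t-s_b)^{-3/2})$. Just after each time $s_b$ the set $K$ stays away from $\operatorname{supp}\varphi_b$, so $h_i|_K$ is continuous. The next lemma is the only place where we use that the $d_i$ are different.

\begin{lemma}\label{lem:runge}
The triples $(h_1,h_2,h_3)|_K$ are dense in $C(K)^3$.
\end{lemma}
\begin{proof}
Let $\pi_1,\pi_2,\pi_3$ be signed measures on $K$ such that $\sum_i\int h_i\,d\pi_i=0$ for all choices of the $\varphi_b$. By the Hahn--Banach theorem it suffices to show that they vanish.

Put $R_i(x,t)=\sum_{l\in\Z}\pa_x^2g_i(x,t+l)$ and $k_{il}=\sqrt{2\pi\ii l/d_i}$, with positive real part for $l\ne0$. The Laplace transform of $g_i$ gives the Fourier series
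\begin{equation}\label{fourier}
R_i(x,t)=\sum_{l\ne0}\frac{k_{il}}{2d_i}\exp(2\pi\ii lt-k_{il}|x|)\qquad(x\ne0).
\end{equation}
Our assumption says that the functions
\[
\psi_b(y)=\sum_i\int_KR_i(x-y,t-s_b)\,d\pi_i(x,t),\qquad b=1,\dots,6,
\]
vanish on $(-1,1)$.

Let $b$ be odd, and represent the points of $K$ with $0<t-s_b\le1$. Those with $t-s_b<\lambda$ lie on $\{x=1\}$. Hence the integrands extend holomorphically, with a uniform bound, to a complex neighbourhood of any $y<1$. So $\psi_b$ is analytic on $(-\infty,1)$, and it vanishes there. For $y<-1$, formula \eqref{fourier} yields
\[
0=\sum_i\sum_{l\ne0}\frac{k_{il}}{2d_i}\,c_{il}\,\exp(-2\pi\ii lb\lambda)\exp(k_{il}y),\qquad
c_{il}=\int_K\exp(2\pi\ii lt-k_{il}x)\,d\pi_i .
\]
The series converges absolutely. Its exponents lie on the rays $\arg k=\pm\pi/4$ and have no finite accumulation point. Letting $y\to-\infty$, we see successively that the total coefficient of each exponent $k$ is zero.

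A given $k$ equals $k_{il}$ for at most three pairs $(i,l_i)$. The integers $l_i=d_ik^2/(2\pi\ii)$ are pairwise different, and so are the numbers $\exp(-4\pi\ii l_i\lambda)$, because $\lambda$ is irrational. The equations for $b=1,3,5$ thus form a Vandermonde system, and all $c_{il}$ vanish. The same argument applies to $b=2,4,6$ and $y>1$. We conclude that
\begin{equation}\label{modes}
\int_K\exp(2\pi\ii lt\pm k_{il}x)\,d\pi_i=0\qquad\text{for all }i\text{ and all }l\ne0 .
\end{equation}

Fix $i$. The locally square integrable function
\[
E(x,t)=-\frac{|x|}{2d_i}+\sum_{l\ne0}\frac{\exp(2\pi\ii lt-k_{il}|x|)}{2d_ik_{il}}
\]
is a fundamental solution of $\pa_t-d_i\pa_x^2$ on the cylinder. Hence $\Psi(y,s)=\int_KE(x-y,t-s)\,d\pi_i$ is locally integrable and $-\pa_s\Psi-d_i\pa_y^2\Psi=\pi_i$. By \eqref{modes}, $\Psi$ equals an affine function $\alpha_-(y)$ for $y<-1$ and an affine function $\alpha_+(y)$ for $y>1$. Off $K$ it solves the backward heat equation and is therefore analytic in $y$. Consequently, almost everywhere,
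\[
\Psi=\alpha_-(y)\quad\text{for }y<\Gamma_\infty(s),\qquad\Psi=\alpha_+(y)\quad\text{for }y>\Gamma_\infty(s).
\]
On each strip $s_b<s<s_{b+1}$ the distribution $-d_i\pa_y^2\Psi=\pi_i$ is a measure, so $\Psi$ has no jump in $y$. Thus $\alpha_-$ and $\alpha_+$ agree both at $y=1$ and at $y=-1$. They coincide, and $\pi_i=0$.
\end{proof}

Let $\Gamma$ and $q$ be continuous $1$-periodic functions with $|\Gamma|\le1$ and
\begin{equation}\label{moments}
\int_0^1q=\int_0^1\Gamma q=0 .
\end{equation}
The one-dimensional potential of $q$, evaluated on the curve $\Gamma$ itself, is
\[
L_iq(t)=\sum_{j\in\Z}\int_j^{j+1}g_i\big(\Gamma(t)-\Gamma(s),t-s\big)\,q(s)\,ds .
\]
By \eqref{moments} and Taylor's formula, the terms with $t-j\ge2$ are bounded by $C\|q\|_{1,(0,1)}(t-j)^{-3/2}$. Let $\Sigma=\{\omega\in\R^3_+:\omega_1+\omega_2+\omega_3=1\}$ be the closed simplex.

\begin{lemma}\label{lem:cell}
There are a nonconstant $1$-periodic Lipschitz function $\Gamma$ with $|\Gamma|\le1$ and continuous functions $Q_1,Q_2,Q_3$ on $\Sigma\times(\R/\Z)$ such that each $Q_i(\omega,\cdot)$ satisfies \eqref{moments} and, for all $\omega$ and $t$,
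\begin{equation}\label{cell}
\sum_i\omega_iQ_i(\omega,t)=0,\qquad\sum_i\big(L_iQ_i(\omega,\cdot)\big)(t)\ge1 .
\end{equation}
\end{lemma}
\begin{proof}
For large $c$, let $\Gamma$ be obtained from $\Gamma_\infty$ by replacing the jump at $s_b$ by a linear crossing with speed $c$ during $I_b=[s_b,s_b+2/c]$. Given $\varphi_1,\dots,\varphi_6$, define
\[
z(t)=\varphi_b''(\Gamma(t))\ \text{ on }I_b,\qquad z(t)=0\ \text{ elsewhere},\qquad q=cz .
\]
Then $q$ satisfies \eqref{moments}, and $\|q\|_{1,(0,1)}$ is independent of $c$. Define $X(t)\in K$ by $X(t)=(\Gamma(t),s_b)$ on $I_b$ and $X(t)=(\Gamma(t),t)$ elsewhere. We claim that
\begin{equation}\label{fast}
\sup_t\big|L_iq(t)-h_i(X(t))-z(t)\big|\longrightarrow0\qquad\text{as }c\to\infty .
\end{equation}

Let $s_b\le t<s_{b+1}$. Substituting $y=\Gamma(s)$, we see that each crossing before the $b$-th contributes the corresponding term of \eqref{hi} at $X(t)$, up to $O(1/c)$. The tails of both series are small uniformly in $c$. If $t\notin I_b$, the same holds for the $b$-th crossing, because $\Gamma(t)=\pm1$ has positive distance from $\operatorname{supp}\varphi_b$. If $t\in I_b$, that term is absent from \eqref{hi}, and the substitution $\tau=c^2(t-s)$ shows that the $b$-th crossing contributes
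\[
\int_0^\infty\frac{\exp(-\tau/4d_i)}{\sqrt{4\pi d_i\tau}}\ \varphi_b''\Big(\Gamma(t)\mp\frac\tau c\Big)\,d\tau=\varphi_b''(\Gamma(t))+O(1/c).
\]
Here the kernel has integral one \emph{for every $d_i$}. This proves \eqref{fast}.

For $l=1,2,3$, Lemma \ref{lem:runge} provides sources for which $|h_i-\delta_{il}|\le1/20$ on $K$ for all $i$. Let $z^l$ and $q^l$ be the corresponding functions. By \eqref{fast} we can fix $c$ so large that
\[
|L_iq^l(t)-\delta_{il}-z^l(t)|\le\tfrac1{10}\qquad\text{for all }i,l,t .
\]
Given $\omega^0\in\Sigma$, choose $p\in\R^3$ with $\sum p_i^2=1$ and $\sum p_i=\sum\omega_i^0p_i=0$, and put $q=\sum_lp_lq^l$. The functions $z^l$ cancel in the following sum:
\[
\sum_ip_iL_iq(t)\ge1-\tfrac1{10}\Big(\sum_i|p_i|\Big)^2\ge\tfrac7{10}.
\]
Let $p(\omega)$ be the orthogonal projection of $p$ onto $\omega^\perp$. Then $Q_i(\omega,t)=2p_i(\omega)q(t)$ has all required properties for $\omega$ near $\omega^0$. These properties are preserved under convex combinations, so a partition of unity on the compact set $\Sigma$ completes the proof.
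\end{proof}

\subsection{Sustaining a high concentration}
The following proposition is the core of the paper.

\begin{proposition}\label{prop:hot}
There are $A\ge1$ and $r_*>0$, depending only on $n,d_1,d_2,d_3$, with the following property. Let $0<r\le r_*$, and let $\gamma_0:[0,\infty)\to[\frac32,\frac72]$ have Lipschitz constant at most $r^{-1/2}$. Then there are a Lipschitz curve $\gamma$ and measurable functions $q_1,q_2,q_3$ on $[0,\infty)$ with
\[
|\gamma-\gamma_0|\le2r,\qquad|q_i|\le r^{-A},\qquad q_1+q_2+q_3=0,
\]
such that the functions $w_i=1+P_i[\gamma,q_i]$ are nonnegative on $\R^n\times\R$ and
\[
w_1+w_2+w_3\ge r^{-2}\qquad\text{whenever }|x|=\gamma(t)\text{ and }t\ge r .
\]
\end{proposition}
\begin{proof}
Fix $\Gamma$ and $Q_i$ from Lemma \ref{lem:cell}. We will choose a small amplitude $\kappa>0$, then a scale ratio $\delta\le\kappa^2$, and put $r_*=\delta^2$. The constants $C$ below are independent of $\kappa,\delta,r$ and of the step $k$. Set $\rho_k=r\delta^k$ for $k\ge-1$, and
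\[
\gamma_{k+1}(t)=\gamma_k(t)+\rho_k\Gamma(t/\rho_k^2)\qquad(k\ge0).
\]
Since $r^{-1/2}\le1/\rho_{-1}$, we have
\begin{equation}\label{lip}
|\gamma_k-\gamma_0|\le2r,\qquad\operatorname{Lip}\gamma_k\le\frac C{\rho_{k-1}}=\frac{C\delta}{\rho_k}.
\end{equation}

We construct densities $q_i^k$ with $\sum_iq_i^k=0$, starting from $q_i^0=0$. Write
\[
w_i^k=1+P_i[\gamma_k,q_i^k],\qquad U_i^k(t)=w_i^k(\gamma_k(t)e,t).
\]
The induction hypotheses are that, for all $t,t'\ge0$ and all $i$,
\begin{gather}
0<U_i^k(t')\le2U_i^k(t)\big(1+|t-t'|/\rho_k^2\big)^{1/4},\label{H1}\\
|q_i^k(t)|\le U_i^k(t)/\rho_{k-1},\label{H2}\\
[w_i^k]_{[t-\rho_{k-1}^2,\,t+\rho_{k-1}^2]}\le U_i^k(t)\,\rho_{k-1}^{-1/2}.\label{H3}
\end{gather}
They hold for $k=0$. Each species is measured against its own size, since the three concentrations need not stay comparable. From \eqref{H3} and \eqref{lip} we get
\begin{equation}\label{slow}
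\Big|\frac{U_i^k(t')}{U_i^k(t)}-1\Big|\le C\Big(\frac{|t-t'|}{\rho_{k-1}^2}\Big)^{1/4}\qquad\text{for }|t-t'|\le\rho_{k-1}^2 .
\end{equation}

\medskip
\noindent\emph{Step 1: the new densities.} Let $\rho=\rho_k$ and $\omega(t)=U^k(t)/|U^k(t)|\in\Sigma$. Divide $[0,\infty)$ into blocks $B=[t_B,t_B+\rho^2)$, and put $y_B=\gamma_k(t_B)$. On $B$ we define
\begin{equation}\label{new}
q_i^{k+1}(t)=q_i^k(t)+\frac{\kappa\,a(y_B)\,U_i^k(t_B)}\rho\,Q_i\Big(\omega(t_B),\frac t{\rho^2}\Big)+\alpha_i+\beta_i\Gamma\Big(\frac t{\rho^2}\Big).
\end{equation}
The constants $\alpha_i,\beta_i$ depend on $B$ and are chosen so that
\begin{equation}\label{match}
\int_Bq_i^{k+1}=\int_Bq_i^k,\qquad\int_B\gamma_{k+1}q_i^{k+1}=\int_B\gamma_kq_i^k .
\end{equation}
To see that this is possible, rescale $B$ to $[0,1)$ and put $\hat\gamma=(\gamma_k-y_B)/\rho$, which is $O(\delta)$ by \eqref{lip}. In view of \eqref{moments}, the conditions \eqref{match} read
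\[
\int_0^1(\alpha_i+\beta_i\Gamma)=0,\qquad
\int_0^1(\Gamma+\hat\gamma)(\alpha_i+\beta_i\Gamma)=-\int_0^1\Gamma q_i^k-\frac{\kappa\,a(y_B)U_i^k(t_B)}\rho\int_0^1\hat\gamma\,Q_i .
\]
The matrix of this system does not depend on $i$. It is within $O(\delta)$ of the Gram matrix of $1$ and $\Gamma$, which is invertible. By \eqref{H1} and \eqref{H2}, it follows that on $B$
\begin{equation}\label{sizes}
|q_i^k|+|\alpha_i|+|\beta_i|\le\frac{C\delta\,U_i^k(t_B)}\rho,\qquad|q_i^{k+1}|\le\frac{C\kappa\,U_i^k(t_B)}\rho .
\end{equation}
By the first identity in \eqref{cell}, the right-hand sides of the linear system add up to zero over $i$. Hence $\sum\alpha_i=\sum\beta_i=0$ and $\sum q_i^{k+1}=0$.

\medskip
\noindent\emph{Step 2: the hypotheses persist.} We have $v_i:=w_i^{k+1}-w_i^k=\sum_Bv_{i,B}$, where
\[
v_{i,B}=P_i[\gamma_{k+1},1_Bq_i^{k+1}]-P_i[\gamma_k,1_Bq_i^k].
\]
Lemma \ref{lem:block}(ii) applies thanks to \eqref{match}. With \eqref{sizes} and \eqref{H1} it gives
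\begin{equation}\label{tail}
\|v_{i,B}(t)\|_{\infty,\R^n}+\rho^{1/2}[v_{i,B}]_{[t-\rho^2,t+\rho^2]}\le C\kappa\,U_i^k(t)\Big(1+\frac{|t-t_B|}{\rho^2}\Big)^{-5/4}.
\end{equation}
Summing over $B$, we bound the same norms of $v_i$ by $C\kappa U_i^k(t)$. Since $|\gamma_{k+1}-\gamma_k|\le\rho$, hypothesis \eqref{H3} yields
\begin{equation}\label{ratio}
\frac{U_i^{k+1}(t)}{U_i^k(t)}=1+\frac{v_i(\gamma_{k+1}(t)e,t)}{U_i^k(t)}+O(\delta^{1/2})=1+O(\kappa).
\end{equation}
For small $\kappa$ this ratio lies in $[\frac23,\frac43]$. Then \eqref{H2} for $k+1$ follows from \eqref{sizes} and \eqref{H1}. The seminorm of $w_i^{k+1}$ on $[t-\rho^2,t+\rho^2]$ is at most $(\delta^{1/2}+C\kappa)U_i^k(t)\rho^{-1/2}$. This gives \eqref{H3}, and hence \eqref{slow}, for $k+1$.

It remains to check \eqref{H1}. Let $h=|t-t'|/\rho^2$. If $h\le\delta$, then $U_i^{k+1}(t')/U_i^{k+1}(t)\le1+C\delta^{1/4}\le2$ by \eqref{slow}. If $h>\delta$, then $1+h/\delta^2\ge(1+h)/\delta\ge16(1+h)$, and therefore
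\[
\frac{U_i^{k+1}(t')}{U_i^{k+1}(t)}\le2\,\frac{U_i^k(t')}{U_i^k(t)}\le4(1+h)^{1/4}\le2\Big(1+\frac h{\delta^2}\Big)^{1/4}.
\]
This closes the induction.

\medskip
\noindent\emph{Step 3: the product grows.} We claim that for $t\ge\rho^2/\delta$
\begin{equation}\label{gain}
\frac{v_i(\gamma_{k+1}(t)e,t)}{U_i^k(t)}=\kappa\,\big(L_iQ_i(\omega(t),\cdot)\big)(t/\rho^2)+o(1)\qquad\text{as }\delta\to0,
\end{equation}
uniformly in $t,k,r$ and $\gamma_0$. Fix a large number $H$ and let $\delta<1/H$. By \eqref{tail} and the decay of the series defining $L_i$, the periods with $t-t_B>H\rho^2$ contribute $O(H^{-1/4})$ to both sides.

Consider the remaining blocks. By \eqref{sizes} and Lemma \ref{lem:block}(i), the terms $q_i^k,\alpha_i,\beta_i$ contribute $O(H\delta)$ to the left-hand side. For the main term of \eqref{new} we use $s/\rho^2$ as the variable of integration. By \eqref{slow} and \eqref{lip}, as $\delta\to0$,
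\[
\frac{U_i^k(t_B)}{U_i^k(t)}\to1,\qquad\omega(t_B)-\omega(t)\to0,\qquad
\frac{\gamma_{k+1}(s)-y_B}\rho-\Gamma\Big(\frac s{\rho^2}\Big)\to0\quad(t_B\le s\le t).
\]
Also $\rho\le\delta^2\to0$. So \eqref{flat} shows that
\[
\rho\,a(y_B)\,G_i\big(\gamma_{k+1}(t)e,\gamma_{k+1}(s),t-s\big)
-g_i\Big(\Gamma\Big(\frac t{\rho^2}\Big)-\Gamma\Big(\frac s{\rho^2}\Big),\frac{t-s}{\rho^2}\Big)\longrightarrow0,
\]
uniformly as long as $(t-s)/\rho^2$ stays away from zero. Both kernels are bounded by the integrable function $C((t-s)/\rho^2)^{-1/2}$, and $Q_i$ is uniformly continuous. Hence the contributions of these blocks to the two sides of \eqref{gain} differ by $o(1)$. Since $H$ was arbitrary, \eqref{gain} follows.

Taking logarithms in \eqref{ratio} and using \eqref{gain} and \eqref{cell}, we find
\[
\log\frac{U_1^{k+1}U_2^{k+1}U_3^{k+1}}{U_1^kU_2^kU_3^k}(t)\ge\kappa-C\kappa^2-o(1)\ge\frac\kappa2,
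\]
once first $\kappa$ and then $\delta$ are fixed small enough. This holds for all $k$ and all $t\ge r$, because $\rho_k^2/\delta\le r$.

\medskip
\noindent\emph{Step 4: conclusion.} Take $k=\lceil12\kappa^{-1}\log(1/r)\rceil$, $\gamma=\gamma_k$ and $q_i=q_i^k$. For $t\ge r$ the product of the $U_i^k$ is at least $r^{-6}$, so their sum is at least $r^{-2}$. By \eqref{H2} and \eqref{ratio}, $|q_i|\le2^k/\rho_{k-1}\le r^{-A}$ with $A=A(\kappa,\delta)$. Finally, $w_i$ is continuous, equals $1$ at $t=0$ and at spatial infinity, is positive on the moving sphere, and solves the heat equation elsewhere. By the maximum principle it is nonnegative.
\end{proof}

\subsection{Construction of the nonlinearities}\label{sec:assembly}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
For $l\ge1$ let $F_i^l=(\pa_t-d_i\Delta)(\bar u_i^l-\bar u_i^{l-1})$. By \eqref{law}, $\sum_iF_i^l=0$. We extend $F^l$ beyond $t=2T$ to an element of $C_c^\infty(\cS\times(0,\infty))^3$ with the same property. It vanishes for $t\le\tau_l$, and
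\begin{equation}\label{target}
\bar u_i^l=1+\sum_{l'\le l}\cN_iF_i^{l'}\qquad\text{on }\Omega\times[0,2T].
\end{equation}

\medskip
\noindent\emph{Step 1: scales and times.} Let $0<r_0\le\min\{r_*,\tau_1/2\}$ be small, and put
\[
r_j=r_{j-1}^{9A},\qquad\eta_j=r_j^{4A}\qquad(j\ge1).
\]
Choose integers $0=j_0<j_1<\cdots$ such that for $l\ge1$ and all $i$
\begin{equation}\label{choice}
2r_{j_l}\le\tau_{l+1}-\tau_l,\qquad4l\,r_{j_l}\le1,\qquad r_{j_l}\|F^l\|_\infty\le1,\qquad r_{j_l}\le r(F_i^l,2^{-l}r_0).
\end{equation}
The last threshold is the one from Lemma \ref{lem:sweep}. With $\tau_0=0$, define
\[
t_j=\tau_{l-1}+\sum_{j_{l-1}\le j'<j}r_{j'}\qquad\text{for }j_{l-1}<j\le j_l .
\]
Then $t_{j+1}\ge t_j+r_j$ for all $j\ge1$, and
\begin{equation}\label{times}
\tau_{l-1}<t_j-\eta_j<t_j+r_j\le\tau_l\qquad\text{for }j_{l-1}<j\le j_l .
\end{equation}

\medskip
\noindent\emph{Step 2: a chain of spheres.} We define curves $\gamma^j$ and densities $q^j$ on $[t_j,\infty)$ by induction on $j\ge1$. Take a zigzag of speed $r_j^{-1/2}$ which starts at time $t_j$ from $\gamma^{j-1}(t_j)$, or from $2$ if $j=1$. Apply Proposition \ref{prop:hot} to it, with $r=r_j$ and with time shifted by $t_j$. All these curves stay within $2\sum_jr_j\le1/2$ of $[2,3]$. Put
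\[
\mu_i^j=\chi_{\eta_j}*\mu[\gamma^j,q_i^j],\qquad W_i^j=1+\Phi_i*\mu_i^j .
\]
Then $\sum_i\mu_i^j=0$, and $W_i^j\ge0$ as the mollification of a nonnegative function.

Let $M_j$ be the closed $\eta_j$-neighbourhood in $\R^{n+1}$ of $\{|x|=\gamma^j(t),\ t\ge t_j+r_j\}$. By Lemma \ref{lem:block}(i), for $t\le2T+1$ the potentials $P_i[\gamma^j,q_i^j]$ vary by at most $Cr_j^{-A}\eta_j^{1/4}=C$ over a distance $2\eta_j$. For small $r_0$, Proposition \ref{prop:hot} therefore gives
\begin{equation}\label{hot}
\sum_iW_i^j\ge\tfrac12r_j^{-2}\qquad\text{on }M_j\cap\{t\le2T\}.
\end{equation}

The total source carried by the $j$-th sphere is
\[
J^j=\begin{cases}r_j\mu^j+(F^l)_{\gamma^j,\eta_j}&\text{if }j=j_l\text{ for some }l\ge1,\\ r_j\mu^j&\text{otherwise.}\end{cases}
\]
It is smooth, it is supported in $\overline B_4\times[t_j-\eta_j,\infty)$, and its components add up to zero. A density bounded by $1$ has a mollification bounded by $C/\eta_j$. So \eqref{choice} implies
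\begin{equation}\label{Jsize}
|J^j|\le Cr_j^{-5A}=Cr_{j-1}^{-N},\qquad N:=45A^2 .
\end{equation}
Let $j\ge2$. During the initial period $t_j\le t\le t_j+r_j$ we have $|\gamma^j(t)-\gamma^{j-1}(t_j)|\le r_j^{1/2}+2r_j$. Since $t_j\ge t_{j-1}+r_{j-1}$ and $r_j^{1/2}+3r_j+\eta_j\le\eta_{j-1}$, it follows that
\begin{equation}\label{support}
\operatorname{supp}J^j\subset M_{j-1}\cup M_j .
\end{equation}

\medskip
\noindent\emph{Step 3: the solutions.} Define $u_i^l=1+\sum_{j\le j_l}\cN_iJ_i^j$. By \eqref{target}, \eqref{choice} and Lemma \ref{lem:sweep},
\[
\Big|u_i^l-\bar u_i^l-\sum_{j\le j_l}r_j\,\cN_i\mu_i^j\Big|\le r_0\qquad\text{on }\Omega\times[0,2T].
\]
We apply \eqref{cheap} to each $\mu^j$ and obtain, for $0\le t\le2T$,
\[
\|u^l(t)-\bar u^l(t)\|_{1,\Omega}\le Cr_0,\qquad u_i^l\ge c_0-Cr_0+\sum_{j\le j_l}r_jW_i^j .
\]
The constant is independent of $r_0$ and $l$, so we may take $r_0$ with $Cr_0\le\min\{\varepsilon,c_0/2\}$. This gives the inequalities in (iii). In addition, \eqref{hot} and \eqref{support} show that
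\begin{equation}\label{level}
\sum_iu_i^l\ge\frac1{2r_{j-1}}\qquad\text{on }\operatorname{supp}J^j\cap\{t\le2T\},\quad2\le j\le j_l .
\end{equation}

\medskip
\noindent\emph{Step 4: the nonlinearities.} Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,\frac14]$ and $\zeta=1$ on $[\frac12,\infty)$. Let $\zeta_T:\R\to[0,1]$ be smooth, with $\zeta_T(t)=1$ for $t\le2T$ and $\zeta_T(t)=0$ for $t\ge\frac52T$. Set
\begin{equation}\label{f}
f(x,t,v)=\zeta_T(t)\prod_{i=1}^3\zeta\Big(\frac{v_i}{c_0}\Big)
\bigg[J^1(x,t)+\sum_{j\ge2}\zeta\big(r_{j-1}(v_1+v_2+v_3)\big)J^j(x,t)\bigg],
\end{equation}
and define $f^l$ by restricting the sum to $j\le j_l$.

Only indices with $1/r_{j-1}<4|v|$ contribute to the sum. It is therefore locally finite in $v$, and $f$ is smooth in all variables, also at $t=T$. The numbers $r_{j-1}^{-N}$ grow at least geometrically, so \eqref{Jsize} gives \eqref{A3} for $f$ and all $f^l$ with one constant. These functions vanish if some $v_i=0$, and their components add up to zero. This proves (i).

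Each $f^l$ is a finite sum, and so it is bounded with bounded derivatives. The terms with $j>j_l$ vanish for $|v|\le l$ by \eqref{choice}, and for $t\le\tau_l$ by \eqref{times}. This proves (ii).

Finally, $u_i^l\ge c_0/2$ and \eqref{level} give $f^l(x,t,u^l(x,t))=\sum_{j\le j_l}J^j(x,t)$ on $\Omega\times[0,2T]$. Hence $u^l$ is the classical solution with nonlinearity $f^l$ on this interval, and (iii) follows.
\end{proof}

\section{Application to weak and renormalised solutions}\label{sec:appl}
To exclude all renormalised solutions, and not only continuations of the classical one, we need the following observation.

\begin{lemma}\label{lem:renweak}
Assume \eqref{A1} and \eqref{A2}, and let $u$ be a renormalised solution on $(0,T')$. If $f_i(u)\in L^1(\Omega\times(0,T'))$ for one index $i$, then $u_i$ is given by Duhamel's formula.
\end{lemma}
\begin{proof}
Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Take $\xi_k\in C_c^\infty(\R^m)$ with $\xi_k(u)=u_i\chi(\sum_ju_j/k)$ on $\R^m_+$. We use it in \eqref{ren}, with a test function satisfying $\nabla\psi\cdot\nu=0$.

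By \eqref{A2}, $\sum_j\pa_j\xi_k(u)f_j(u)=\chi(|u|/k)f_i(u)$, which converges to $f_i(u)$ in $L^1$. The second derivatives of $\xi_k$ are $O(1/k)$ on $\R^m_+$, so the quadratic term tends to zero by \eqref{infty}. Moreover,
\[
\Big|\sum_jd_j\pa_j\xi_k(u)\nabla u_j-d_i\nabla\xi_k(u)\Big|=O\big(|\nabla u|\,1_{\{k\le|u|\le2k\}}\big).
\]
The set $\{|u|\ge k\}$ has measure $O(1/k)$, so the right-hand side tends to zero in $L^1$ by \eqref{infty} and the Cauchy--Schwarz inequality. Integrating by parts and letting $k\to\infty$, we get
\[
-\int_\Omega u_{i0}\psi(\cdot,0)-\iint u_i(\pa_t\psi+d_i\Delta\psi)=\iint f_i(u)\psi .
\]
Duhamel's formula gives an integrable solution of this identity, and testing with solutions of the backward Neumann problem shows that it is the only one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A parabolic rescaling only multiplies $f$ by a constant, so we may assume $\overline B_6\subset\Omega$. We write $u=(v,y)$ with $v\in\R^3$. It suffices to treat $y=(y_0,\dots,y_n)\in\R^{n+1}$, since further species can be given the data $1$ and the reaction term $0$.

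\medskip
\noindent\emph{Step 1: encoding position and time.} Let $\beta$ be smooth and nondecreasing, with $\beta(s)=s$ for $s\le26$ and $\beta$ constant for $s\ge30$. Let $\chi_0\in C_c^\infty(B_6;[0,1])$ equal $1$ near $\overline B_5$. Let the components of $Y=(Y_0,\dots,Y_n)$ solve the Neumann heat equations with coefficients $d_4,\dots,d_{n+4}$ and the positive data
\[
Y_0(x,0)=1+\beta(|x|^2),\qquad Y_j(x,0)=7+x_j\chi_0(x)\quad(1\le j\le n).
\]
The map $Y$ is smooth up to $t=0$, and $\pa_tY(x,0)=(2nd_4,0,\dots,0)$ on $\overline B_5$. Thus $Y$ is injective and has invertible differential on $\overline B_5\times\{0\}$. For small $T$ it is therefore an embedding of $\overline B_5\times[0,3T]$ into $\R^{n+1}$. Looking at $Y_0$, we also see that for small $T$
\begin{equation}\label{separate}
Y\big(\overline B_4\times[0,3T]\big)\cap Y\big((\overline\Omega\setminus B_5)\times[0,3T]\big)=\emptyset .
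\end{equation}

\medskip
\noindent\emph{Step 2: the prescribed oscillation.} Fix $\varphi\in C_c^\infty(\cS;[0,\frac12])$ with $b:=\int\varphi>0$. Take $T$ as in Step 1 and so small that $2T(d_1+d_2)\|\Delta\varphi\|_\infty\le\frac14$. Put $\tau_l=(1-2^{-l})T$. Let $\vartheta_0=0$, and for $l\ge1$ choose smooth functions $\vartheta_l:[0,2T]\to[-1,1]$ with
\[
\vartheta_l=\vartheta_{l-1}\ \text{ on }[0,\tau_l],\qquad\vartheta_l(\tau_{l+1})=(-1)^l,\qquad\vartheta_l(t)=\cos(lt)\ \text{ on }[T,2T].
\]
With $\phi_l(x,t)=\varphi(x)\int_0^t\vartheta_l$, define
\[
\bar u_1^l=1+(\pa_t-d_2\Delta)\phi_l,\qquad\bar u_2^l=1-(\pa_t-d_1\Delta)\phi_l,\qquad\bar u_3^l=1 .
\]
These functions satisfy \eqref{law}, because the two heat operators commute. They take values in $[\frac14,\frac74]$, and $\int_\Omega\bar u_1^l(t)=|\Omega|+b\vartheta_l(t)$. We apply Theorem \ref{thm:flex} with $c_0=\frac14$ and a small $\varepsilon$ to be fixed below. Denote the resulting nonlinearities by $\tilde f,\tilde f^l$ and the solutions by $v^l$.

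\medskip
\noindent\emph{Step 3: the autonomous system.} Define
\[
f(v,y)=\big(\tilde f(Y^{-1}(y),v),\,0\big)\quad\text{if }y\in Y(B_5\times(0,3T)),\qquad f(v,y)=0\quad\text{otherwise},
\]
where $Y^{-1}$ is the inverse of the embedding from Step 1. Define $f^l$ from $\tilde f^l$ in the same way. By the support property in Theorem \ref{thm:flex}(i), these functions are smooth. They satisfy \eqref{A1}--\eqref{A3} uniformly in $l$. Each $f^l$ is bounded, globally Lipschitz, and equal to $f$ on $\{|u|\le l\}$. By \eqref{separate},
\begin{equation}\label{decode}
f(v,Y(x,t))=(\tilde f(x,t,v),0)\qquad\text{for all }x\in\overline\Omega,\ 0\le t\le3T,\ v\in\R^3,
\end{equation}
and likewise for $f^l$.

Let $u_0=(\one,Y(\cdot,0))$. On $[0,2T]$, the solution with nonlinearity $f^l$ is $u^l=(v^l,Y)$. By Theorem \ref{thm:flex}(ii), the classical solution $u$ with nonlinearity $f$ equals $u^l$ on $[0,\tau_l]$. In particular $T_{\max}\ge T$.

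Fix $\xi\in C_c^\infty(\R^m)$ with $\xi(v,y)=v_1$ whenever $v\in[0,2]^3$ and $y$ lies in the range of $Y$. Since $\xi$ is Lipschitz, we can choose $\varepsilon$ so that the functions $Z_l(t)=\int_\Omega\xi(u^l(t))-|\Omega|$ satisfy
\begin{equation}\label{osc}
|Z_l(t)-b\vartheta_l(t)|+\Big|\int_\Omega u_1^l(t)-|\Omega|-b\vartheta_l(t)\Big|\le\frac b4\qquad(l\ge1,\ 0\le t\le2T).
\end{equation}

\medskip
\noindent\emph{Proof of (i).} We have $u(\tau_l)=u^l(\tau_l)$ and $\vartheta_l(\tau_l)=(-1)^{l-1}$ for $l\ge2$. By \eqref{osc}, neither $\int_\Omega u_1(t)$ nor $\int_\Omega\xi(u(t))$ converges as $t\uparrow T$. Hence $T_{\max}=T$.

\medskip
\noindent\emph{Proof of (ii).} Let $\hat u=(\hat v,\hat y)$ be a weak or a renormalised solution on $(0,T')$, $T'\ge T$. The reaction terms of $\hat y$ vanish, so $\hat y=Y$; in the renormalised case this follows from Lemma \ref{lem:renweak}. By \eqref{decode}, the reaction term of $\hat v$ on $(0,\tau_l)$ is then $\tilde f^l(x,t,\hat v)$, which is bounded and globally Lipschitz in $\hat v$. So $\hat v$ satisfies Duhamel's formula there, again by Lemma \ref{lem:renweak} in the renormalised case. Gronwall's inequality in $L^1(\Omega)$ gives $\hat v=v^l$ on $(0,\tau_l)$. Consequently $\hat u=u$ on $(0,T)$.

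If $\hat u$ is a weak solution, then $\int_\Omega u_1(t)=\int_\Omega u_{10}+\int_0^t\!\int_\Omega f_1(\hat u)$ converges as $t\uparrow T$. If $\hat u$ is a renormalised solution, then \eqref{ren} with $\psi=\psi(t)$ shows that $\frac d{dt}\int_\Omega\xi(u(t))\in L^1(0,T)$, so $\int_\Omega\xi(u(t))$ converges. Both conclusions contradict (i).

\medskip
\noindent\emph{Proof of (iii).} Suppose that a subsequence of $(u^l)$ converges almost everywhere in $\Omega\times I$, where $I\subset(T,2T)$. Along it, $Z_l$ converges in $L^1(I)$ by dominated convergence. The Riemann--Lebesgue lemma then gives $\int_IZ_l(t)\cos(lt)\,dt\to0$. But by \eqref{osc},
\[
\int_IZ_l(t)\cos(lt)\,dt\ge b\int_I\cos^2(lt)\,dt-\frac{b|I|}4\longrightarrow\frac{b|I|}4>0 .
\]
This contradiction completes the proof.
\end{proof}

\begin{remark}
The proof of (ii) shows that the classical solution satisfies, for some $R<\infty$,
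\[
\int_0^T\!\!\int_\Omega|f_1(u)|=\infty\qquad\text{and}\qquad\int_0^T\!\!\int_{\{|u|\le R\}}|\nabla u|^2=\infty .
\]
Thus \eqref{A1}--\eqref{A3} do not control the gradient even on the set where all concentrations are bounded.
\end{remark}

\begin{remark}
If bounded coefficients depending on $(x,t)$ are allowed, the behaviour in Theorem \ref{thm:main}(i) occurs for three species with a monomial rate. We may take $N$ to be an integer. The first three components $v$ of the classical solution satisfy $v_i\ge1/8$, so $|\tilde f(x,t,v)|\le C(v_1v_2v_3)^N$. Hence they solve
\[
\pa_tv_i-d_i\Delta v_i=c_i(x,t)\,(v_1v_2v_3)^N,\qquad c_1+c_2+c_3=0,
\]
with coefficients $c_i$ that are smooth and bounded on $\overline\Omega\times[0,T)$. This classical solution has no weak or renormalised continuation either.
\end{remark}

\end{document}
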